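\documentclass{article}

\usepackage{amsfonts,amsthm,mathtools,enumerate,amssymb,mathrsfs}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}{Question}
\newtheorem{theorema}{Theorem}
\newtheorem{corollaria}[theorema]{Corollary}
\renewcommand{\thetheorema}{\Alph{theorema}}

\DeclareMathOperator{\sech}{sech}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal D}
\def\e{\varepsilon}
\def\f{\varphi}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\title{Existence of Accelerating Trajectories of Driven Elliptical Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the \emph{driven elliptical billiard}: a free particle that reflects elastically inside a noncircular ellipse whose semi-axes vary periodically in time. At every instant the table is integrable. Unbounded growth of the energy (\emph{Fermi acceleration}) has been observed numerically in this system, but has been proved only after deforming the ellipse into a nonintegrable table. We prove it for the exact ellipse, and for every nonconstant real-analytic driving. Some trajectories gain energy at least like a power of the time, and like $t\log t$ if the eccentricity has a nondegenerate critical point. Others have unbounded energy but return infinitely often to a bounded range of energies. The mechanism is the unbounded twist of the return map near the separatrix.
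\end{abstract}

\section{Introduction}

Let $a>b>0$ be $1$-periodic functions of the time $t$, and consider the moving table
\[
\mathcal E(t)=\left\{X\in\R^2:\ \frac{X_1^2}{a(t)^2}+\frac{X_2^2}{b(t)^2}\le 1\right\}.
\]
A particle travels with constant velocity inside $\mathcal E(t)$. When it meets the boundary, the normal component of its velocity relative to the wall changes sign, and the tangential component is kept. We call this system the \emph{driven elliptical billiard}, and we write $E(t)=\frac12|\dot X(t)|^2$ for the energy of the particle.

Whether a periodically moving wall can give a particle an unlimited amount of energy is a problem going back to Fermi and Ulam \cite{fermi,ulam}. For sufficiently smooth motions it cannot do so in an interval \cite{LL} or in a disc \cite{KP}. The ellipse was investigated in 1996 by Koiller, Markarian, Oliffson Kamphorst and Pinto de Carvalho, whose experiments showed no acceleration \cite{KMKP}. In 2008 Lenz, Diakonos and Schmelcher reached the opposite conclusion, also numerically \cite{LDS}. These works leave the following questions.

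\begin{question}\label{q1}
Does the driven elliptical billiard have trajectories with unbounded energy?
\end{question}

\begin{question}\label{q2}
If so, for which motions of the axes?
\end{question}

Two considerations make this model a test case.
\begin{enumerate}[(I)]
\item The conjecture of Loskutov, Ryabov and Akinshin attributes acceleration to chaos in the static table \cite{LRA}, and the mechanism of Gelfreich and Turaev needs a horseshoe there \cite{GT}. The static ellipse is integrable, so any instability has to be produced by the driving itself.
\item At high energy the table changes slowly compared with the particle, and the system has two adiabatic invariants. Question \ref{q1} therefore asks for unbounded Arnold diffusion in an explicit system, with no freedom to add a generic perturbation.
\end{enumerate}

\subsection*{Main Results}

We write $f\asymp g$ if $f/g$ lies between two positive constants.

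\begin{theorema}\label{thmA}
Let $a>b>0$ be real-analytic $1$-periodic functions, not both constant. Then the billiard in $\mathcal E(t)$ has a trajectory whose energy tends to infinity. More precisely, there are an odd integer $j\ge1$, a number $\gamma\in(0,1]$, and a trajectory such that
\[
E(t)\asymp\left(t\log^j t\right)^{\gamma}\qquad\text{as }t\to+\infty.
\]
If $b/a$ has a nondegenerate critical point, one can take $j=\gamma=1$.
\end{theorema}

The amplitude of the driving may be arbitrarily small or large, and the eccentricity may be constant. The exponents are explicit: $\gamma=2/(1+\beta)$, with $j$ and $\beta$ as in the proof of Lemma \ref{lem_window}. The construction can lower the energy as well as raise it, which gives a second type of unbounded motion.

\begin{theorema}\label{thmB}
Under the hypotheses of Theorem \ref{thmA} there is a trajectory with
\[
\liminf_{t\to+\infty}E(t)<\infty,\qquad \limsup_{t\to+\infty}E(t)=\infty .
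\]
\end{theorema}

The harmonic driving simulated in \cite{LDS} is a particular case.

\begin{corollaria}\label{corC}
Let $a>b>0$ be trigonometric polynomials of degree at most one in $2\pi t$, not both constant. There is a trajectory with $E(t)\asymp t\log t$ if $b/a$ is not constant, and one with $E(t)\asymp\sqrt{t\log t}$ if $b/a$ is constant.
\end{corollaria}

All three statements follow from Theorem \ref{thm_step} in Section \ref{sec_acc}. Its proof shares the theme of unbounded twist with the work of Barbieri and Clarke on coin billiards \cite{BC}. Near the boundary of its phase space, the coin map is a kick followed by a twist of unbounded strength. They show that such a map has a sequence of \emph{vertically-mapped graphs}, that an invariant curve meets at most one of them, and that a nontrivial kick then prevents a foliation by invariant curves.

We find a similar structure near the separatrix of the ellipse. A fast particle bouncing along the major axis can make an excursion along the separatrix. This kicks both its energy and the quantity $K$ that vanishes on the separatrix. The phase of the next excursion is shifted by $\log|K|$, which is the unbounded twist. The kicks change sign when the eccentricity passes through an extremum. We arrange one excursion just before such an instant and one just after it, so that the two kicks of $K$ cancel and the particle is recaptured by the major axis. An argument that can be phrased with vertically-mapped graphs shows that the two kicks of the energy need not cancel, and that their sum can be given either sign. Because the twist is unbounded, the excursions are separated by about $\log E$ collisions, and this logarithm lifts the gain above the error terms. When the eccentricity is constant, or its extremum is very degenerate, the function $a^3\ddot a$ enters in the same way.

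\subsection*{Responses to the Questions and Comparison with Earlier Work}

\begin{enumerate}
\item \textbf{Existence.} Theorem \ref{thmA} answers Question \ref{q1}. The closest earlier result known to us is that of Dettmann, Fain and Turaev \cite{DFT}; see also the recent account in \cite{LM}. They add a small quartic deformation to $\mathcal E(t)$ and, under a nondegeneracy condition on $a/b$, obtain a trajectory whose energy tends to infinity. Their proof uses the scattering map of a single excursion. At high energy, the domain of that map shrinks to a set of lines as the deformation tends to zero, and the exact ellipse is not covered. We follow them in working near the invariant cylinder of motions along the major axis.

\item \textbf{Classification.} For real-analytic drivings with $a>b$, Question \ref{q2} is answered completely: all trajectories have bounded energy if and only if the table is at rest. The noncircularity cannot simply be dropped, as the energy is bounded when $a\equiv b$ \cite{KP}. Our theorems concern individual trajectories. They make no claim about the growth of ensemble averages measured in \cite{LDS}.

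\item \textbf{Methods.} Return maps with logarithmic twist near a separatrix are classical \cite{Ch}, and Melnikov methods for orbits with several excursions appear in \cite{CKT}. The parametrisation of the separatrix of the ellipse, and Melnikov sums of the kind computed in Lemma \ref{lem_sums}, are found in \cite{DR,DFT}. Lemmas \ref{lem_adiabatic} and \ref{lem_graph} are versions of standard averaging and graph transform arguments. We prove everything that we use.
\end{enumerate}

\subsection*{Structure of the Paper}

Section \ref{sec_map} introduces the static and driven billiard maps. In Section \ref{sec_adiabatic} we choose the time at which the excursions take place and construct an adiabatic invariant. Section \ref{sec_pulse} describes one excursion. In Section \ref{sec_graphs} we select a pair of excursions. The main results are proved in Section \ref{sec_acc}.

\section{The Billiard Mapping}\label{sec_map}

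\subsection{The Static Ellipse}

Consider the ellipse with semi-axes $1$ and $\rho\in(0,1)$. Its foci are $(\pm c,0)$, where $c=\sqrt{1-\rho^2}$. Define $L>0$ by $c=\tanh(L/2)$. Then
\begin{equation}\label{eq_L}
\rho=\sech\frac L2,\qquad \frac1{\sinh L}=\frac{\rho^2}{2c}=\coth L-c,\qquad 2c\coth L=1+c^2 .
\end{equation}
We write boundary points as $q=(Q_1,\rho Q_2)$ with $Q$ on the unit circle. The vector $\nu=(Q_1,Q_2/\rho)$ is an outward normal. Expanding the squares shows that, for every vector $v$,
\begin{equation}\label{eq_joach}
(q\wedge v)^2-c^2v_2^2=\rho^2\left(|v|^2-(v\cdot\nu)^2\right).
\end{equation}

A phase point is a pair $z=(Q,u)$, where $u$ is an inward unit vector. We identify $z$ with $-z$, and denote the billiard map by $T_0$. The orbit along the major axis becomes a fixed point $o$. The reflection $\mathcal S$ in the major axis fixes $o$ and commutes with $T_0$. We denote by $d$ the distance from $z$ to $o$.

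For $s\in\R$ put $\mathsf t_\pm=\tanh(s\pm L/2)$, $\mathsf s_\pm=\sech(s\pm L/2)$, $D=\mathsf t_+-\mathsf t_-$, and
\[
\zeta(s)=\big((\mathsf t_-,\mathsf s_-),\ -(\tanh s,\sech s)\big).
\]
The addition formulas give
\begin{equation}\label{eq_add}
\mathsf s_+\mathsf s_-=\frac D{\sinh L},\qquad \mathsf t_+\mathsf t_-=1-D\coth L .
\end{equation}
They also show that the chord of $\zeta(s)$ ends at $-(\mathsf t_+,\rho\,\mathsf s_+)$, and that its length $\ell$ and direction $u$ satisfy
\begin{equation}\label{eq_chord}
\ell=2\,\mathsf s_+\mathsf s_-\cosh^2s=2-cD,\qquad q\wedge u=c\sech s,\qquad u\cdot\nu=-1 .
\end{equation}
Thus this chord passes through $(-c,0)$. The chord of $-\zeta(s+L)$ starts at its endpoint and passes through $(c,0)$. By the focal property, $T_0\zeta(s)=\zeta(s+L)$. The curves $\zeta$ and $\mathcal S\zeta$ are the separatrices of $o$.

Near $o$, take the representative with $Q$ close to $(-1,0)$ and define analytic coordinates $(x,y)$ by
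\[
q\wedge u-cu_2=\frac{4cx}{1+x^2},\qquad q\wedge u+cu_2=\frac{4cy}{1+y^2}.
\]
In these coordinates $\mathcal S=-\mathrm{Id}$, $\zeta(s)=(e^s,0)$ for $s\ll0$, and $\zeta(s)=(0,e^{-s})$ for $s\gg0$. The difference $T_0(x,y)-(e^Lx,e^{-L}y)$ is odd and vanishes on both axes, so it is $O(|xy|\,d)$.

Writing bars for quantities evaluated at $T_0z$, we define
\begin{align*}
f_1&=\frac{4\bar Q_2^2\;\bar u\cdot\bar\nu}{|\bar\nu|^2},&
f_2&=\int_0^\ell\left(|q+\sigma u|^2-\tfrac13\right)d\sigma,\\
g_1&=\rho^2\left(f_1-4\bar Q_2^2\;\bar u\cdot\bar\nu+2\ell u_2^2\right),&
g_2&=-c^2\int_0^\ell(q_2+\sigma u_2)^2\,d\sigma .
\end{align*}
These functions of $z$ are $\mathcal S$-invariant and vanish at $o$, so they are $O(d^2)$. We set
\[
\Sigma f(s)=\sum_{n\in\Z}f(\zeta(s+nL)),\qquad M(s)=\sum_{n\in\Z}\sech^2\left(s+\tfrac L2+nL\right).
\]

\begin{lemma}\label{lem_sums}
We have
\[
\Sigma f_1=-\frac{4\rho^2}{c},\qquad \Sigma g_1=4\rho^2M,\qquad
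\Sigma f_2=-\frac{c^2}6\,\Sigma f_1,\qquad \Sigma g_2=-\frac{c^2}6\,\Sigma g_1 .
\]
\end{lemma}

\begin{proof}
The sum $\Sigma D=2$ telescopes, so $\Sigma(\mathsf s_+\mathsf s_-)=\rho^2/c$ for every $s$. At $\zeta(s)$ we have $f_1=-4\sech s\,\sech(s+L)$, $\bar Q_2^2=\mathsf s_+^2$ and $2\ell u_2^2=4\,\mathsf s_+\mathsf s_-$. This gives the first two formulas.

By \eqref{eq_add},
\[
\mathsf s_+^2+\mathsf s_-^2=2D\coth L-D^2,\qquad \mathsf t_+^3-\mathsf t_-^3=D^3+3D-3D^2\coth L .
\]
Summing, we get $\Sigma D^2=4\coth L-2M$ and $\Sigma D^3=3\coth L\;\Sigma D^2-4$. Along the chord,
\[
\frac3{\rho^2}\int q_2^2=\ell\left(\mathsf s_+^2+\mathsf s_-^2-\mathsf s_+\mathsf s_-\right)=(2-cD)\big((\coth L+c)D-D^2\big).
\]
By \eqref{eq_L}, the sum of the right-hand side is
\[
4\coth L-(2+c^2-2c\coth L)\,\Sigma D^2=4\coth L-\Sigma D^2=2M .
\]
Hence $\Sigma g_2=-\frac23c^2\rho^2M$. Finally, $|q|^2=(q_1^2+q_2^2/\rho^2)-c^2q_2^2/\rho^2$, and
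\[
\int\left(q_1^2+\frac{q_2^2}{\rho^2}-\frac13\right)=\frac\ell3\left(1-\mathsf t_+\mathsf t_--\mathsf s_+\mathsf s_-\right)=\frac c3(2-cD)D .
\]
Therefore $\Sigma f_2=\frac c3(4-c\,\Sigma D^2)-\frac23c^2M=\frac23c\rho^2$.
\end{proof}

\subsection{The Driven Ellipse}

From now on $a$ and $b$ satisfy the hypotheses of Theorem \ref{thmA}. Put
\[
q=\frac Xa,\qquad d\tau=\frac{dt}{a^2},\qquad \rho=\frac ba,\qquad r=\log\rho,\qquad \kappa=a^3\ddot a .
\]
Primes denote derivatives in $\tau$, and $\Theta$ is the period in $\tau$. The velocity is $v=q'=a\dot X-\dot aX$, and between collisions $q''=-\kappa q$. At a given place and time, the change of velocity is a dilation followed by a translation, so the law of reflection keeps its form. The table is now the ellipse with semi-axes $1$ and $\rho(\tau)$. Since $\kappa\le0$ at a maximum of $a$ and $\kappa\ge0$ at a minimum, $\kappa$ is constant only if $a$ is.

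Define
\[
H=|v|^2+\kappa|q|^2,\qquad K=(q\wedge v)^2-c^2\left(v_2^2+\kappa q_2^2\right).
\]
At high energy $E\asymp H$. Between collisions,
\begin{equation}\label{eq_flight}
H'=\kappa'|q|^2,\qquad K'=2\rho^2r'\left(v_2^2+\kappa q_2^2\right)-c^2\kappa'q_2^2 .
\end{equation}
The wall has velocity $(0,\rho'Q_2)$. So the outgoing velocity $v^+$ at a collision is the mirror image of the incoming one plus $2r'Q_2^2\,\nu/|\nu|^2$. By \eqref{eq_joach}, the jumps of $H$ and $K$ are
\begin{equation}\label{eq_jump}
[H]=\frac J{|\nu|^2},\qquad [K]=\rho^2\big([H]-J\big),\qquad\text{where } J=4r'Q_2^2\left(v^+\cdot\nu-r'Q_2^2\right).
\end{equation}

We describe the state just after a collision by $(z,\tau,\e)$, where $z=(Q,v/|v|)$ and $\e=H^{-1/2}$. Let $T:(z,\tau,\e)\mapsto(\bar z,\bar\tau,\bar\e)$ be the collision map. If time is measured in units of $\e$, then the flight and the reflection depend analytically on $\e$, and at $\e=0$ they reduce to those of the static ellipse with ratio $\rho(\tau)$. The chords of the separatrices, together with the major axis, are uniformly transverse to the boundary. By the implicit function theorem, $T$ is holomorphic in a complex neighbourhood, of fixed size, of the set
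\[
\left\{(z,\tau,0):\ \tau\in\R,\ z\in\{o\}\cup\zeta(\R)\cup\mathcal S\zeta(\R)\right\}.
\]
At real points with small $\e>0$ it is the true collision map. All functions above are extended holomorphically. We fix $\eta>0$ so small that $\zeta(s)$ stays well inside this neighbourhood for $|\im s|\le\eta$.

The map $T$ commutes with $\mathcal S$, so the cylinder $\Lambda=\{z=o\}$ is invariant. We shall often use the following consequence of Cauchy's estimates:
\begin{itemize}
\item[($*$)] if $F(z)$ is holomorphic, $\mathcal S$-invariant and bounded by $B$, then $F(z)=F(o)+O(Bd^2)$.
\end{itemize}
Together with \eqref{eq_flight} and \eqref{eq_jump}, it gives
\begin{equation}\label{eq_slow}
\bar\tau=\tau+\e\left(2+O(|\e|+d^2)\right),\qquad \bar\e=\e+O\left(|\e|^2d^2+|\e|^4\right).
\end{equation}
Near $\Lambda$ we use the coordinates $(x,y)$ of the ellipse with ratio $\rho(\tau)$. Then
\begin{align}
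(\bar x,\bar y)&=\left(e^{L(\tau)}x,\ e^{-L(\tau)}y\right)+O\big((|xy|+|\e|)\,d\big),\label{eq_local}\\
\e^2K&=16c^2xy\left(1+O(d^2)\right)+O\left(|\e|^2d^2\right).\label{eq_Kxy}
\end{align}

\section{The Turning Time and the Adiabatic Invariant}\label{sec_adiabatic}

If $r$ is not constant, we place the origin $\tau=0$ at a local extremum of $r$, choosing a nondegenerate one if there is any. If $r$ is constant then $\kappa$ is not, and we place the origin at a local extremum of $\kappa$. Let $k_1$ and $k_2$ be the orders of vanishing of $r'$ and $\kappa'$ at $0$. Then either $k_1$ is odd, or $k_1=\infty$ and $k_2$ is odd. A small quantity raised to the power $\infty$ is understood to be zero.

Throughout, $P$ is a large real parameter that approximates the speed $|v|$, and $o(1)$ refers to $P\to\infty$. We put
\[
\delta=\frac{\log P}{P},\qquad \mu(\tau)=r'(\tau)-\frac{c(\tau)^2}{6P^2}\,\kappa'(\tau).
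\]
The kicks will be proportional to $\mu$. The next lemma selects a time at which $\mu$ changes sign.

\begin{lemma}\label{lem_window}
There are an odd integer $j\ge1$, a number $\beta\ge1$ and, for every large $P$, real numbers $\tau_P$ and $A$ with $|A|\asymp P^{-\beta}\log^jP$, such that
\begin{equation}\label{eq_mu}
\mu(\tau_P+\delta\xi)=A\left(\xi^j+o(1)\right)
\end{equation}
uniformly for bounded complex $\xi$. Moreover $\lambda=|\tau_P|+\delta$ and $m=\lambda^{k_1}+P^{-2}\lambda^{k_2}$ satisfy
\begin{equation}\label{eq_scales}
\lambda\log^2P\to0,\qquad |A|=O(m),\qquad m=O(\delta),\qquad \frac m\lambda=O\left(\frac{P|A|}{\log P}\right).
\end{equation}
\end{lemma}

\begin{proof}
We have $\mu=A_1\tau^{k_1}(1+O(\tau))-A_2P^{-2}\tau^{k_2}(1+O(\tau))$ with nonzero constants $A_1,A_2$. There are three cases.

(a) If $k_1\le k_2+2$, then $P^{-2}\delta^{k_2}=o(\delta^{k_1})$. Take $\tau_P=0$, $j=\beta=k_1$ and $A=A_1\delta^{k_1}$.

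(b) If $k_1\ge k_2+3$ and $k_2$ is odd, then $\delta^{k_1}=o(P^{-2}\delta^{k_2})$. Take $\tau_P=0$, $j=k_2$, $\beta=k_2+2$ and $A=-A_2P^{-2}\delta^{k_2}$.

In both cases $\lambda=\delta$ and $m\asymp|A|$, which gives \eqref{eq_scales}.

(c) If $k_1\ge k_2+3$ and $k_2$ is even, then $k_1-k_2$ is finite and odd. Let $h=P^{-2/(k_1-k_2)}\ge P^{-2/3}$. The function $h^{-k_1}\mu(h\sigma)$ converges locally uniformly to $A_1\sigma^{k_1}-A_2\sigma^{k_2}$, which has a simple nonzero real root. So $\mu$ has a real zero $\tau_P$ with $|\tau_P|\asymp h$ and $|\mu'(\tau_P)|\asymp h^{k_1-1}$, near which $\mu''=O(h^{k_1-2})$. Take $j=1$, $\beta=1+2(k_1-1)/(k_1-k_2)$ and $A=\delta\mu'(\tau_P)$. Then \eqref{eq_mu} holds because $\delta=o(h)$, and \eqref{eq_scales} holds because $\lambda\asymp h$ and $m\asymp h^{k_1}\le P^{-2}$.
\end{proof}

On a first reading one may keep in mind the case $k_1=1$, where $\tau_P=0$, $j=\beta=1$, and $\lambda$, $m$, $|A|$ are all of order $\delta$.

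Fix an integer $N\ge\beta+3$, with $N\ge k_2$ if $k_2$ is finite.

\begin{lemma}\label{lem_adiabatic}
There is a function $\f(\tau,\e)=\sum_{i<N}\f_i(\tau)\e^i$, with real-analytic $\Theta$-periodic coefficients, such that $I=H-\f$ satisfies
\begin{equation}\label{eq_crude}
\bar I-I=O\left(d^2/|\e|+|\e|^{N+1}\right).
\end{equation}
Near $(\tau,\e)=(0,0)$ we have
\begin{equation}\label{eq_dphi}
\partial_\tau\f=\tfrac13\kappa'(\tau)+O\left(|\e|\,(|\tau|+|\e|)^{\max(k_2-1,0)}\right).
\end{equation}
\end{lemma}

\begin{proof}
Since $\e(\bar I-I)$ is bounded, by ($*$) it is enough to prove \eqref{eq_crude} on $\Lambda$. There the motion is $q_1''=-\kappa q_1$ between fixed walls at $\pm1$. If $k_2=\infty$ we take $\f=0$, so suppose that $k_2$ is finite. The differential of the action of one flight is $\frac12(H\,d\tau-\bar H\,d\bar\tau)$. Hence, with $\tau$ taken modulo $\Theta$, the integral of $H\,d\tau$ is the same over an essential loop and over its image.

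Suppose that $\f_0,\dots,\f_{i-1}$ have been chosen so that the corresponding $I$ satisfies $\bar I-I=\psi_i(\tau)\e^{i+1}+O(\e^{i+2})$. For $i=0$ this holds with $\psi_0=\frac23\kappa'$, by \eqref{eq_flight}. For large $P$, the loop $\{I=P^2\}$ and its image are graphs over the $\tau$-circle. Their heights in $H$ differ by $P^{-i-1}(\psi_i(\tau)+o(1))$, so $\psi_i$ has mean zero. Choose a periodic $\f_i$ with $2\f_i'=\psi_i$. By \eqref{eq_slow}, subtracting $\f_i\e^i$ from $I$ removes the term of order $i+1$. This proves \eqref{eq_crude}, with $\f_0'=\kappa'/3$.

Put $n=|\tau|+|\e|$. On $\Lambda$, each of $\bar H-H$, $\bar\e-\e$ and $\bar I-I$ is $O(|\e|n^{k_2})$. Hence so is $\f(\bar\tau,\e)-\f(\tau,\e)$. Let $\Pi$ be the lowest homogeneous part of the Taylor series of $\partial_\tau\f$ at the origin. The polynomial $\e\int_0^2\Pi(\tau+\e\sigma,\e)\,d\sigma$ is nonzero, as one sees from its highest power of $\tau$. It is therefore the lowest homogeneous part of $\f(\bar\tau,\e)-\f(\tau,\e)$, and so $\deg\Pi\ge k_2$. Thus $\partial_\tau\f-\kappa'/3$ is $O(n^{k_2})$ and divisible by $\e$, which is \eqref{eq_dphi}.
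\end{proof}

We say that a complex point lies in the \emph{window} if
\[
|\tau-\tau_P|\le C\delta,\qquad |P\e-1|\le C\delta .
\]
The constant $C$ is arbitrary but independent of $P$, and later constants may depend on it. In statements about the window, $\rho$, $c$, $L$, $\zeta$, $M$, $f_i$ and $g_i$ refer to the static ellipse with ratio $\rho(\tau_P)$. In the window,
\begin{equation}\label{eq_coeff}
|r'|+P^{-2}|\kappa'|=O(m),\qquad |r''|+P^{-2}|\kappa''|=O(m/\lambda).
\end{equation}

\begin{lemma}\label{lem_onestep}
In the window we have
\begin{align*}
\bar I-I&=Pr'(\tau)f_1(z)+P^{-1}\kappa'(\tau)f_2(z)+O\left(d^2m/\lambda+P^{-N-1}\right),\\
\bar K-K&=Pr'(\tau)g_1(z)+P^{-1}\kappa'(\tau)g_2(z)+O\left(d^2m/\lambda\right).
\end{align*}
\end{lemma}

\begin{proof}
Integrate \eqref{eq_flight} over one flight and add \eqref{eq_jump}. By \eqref{eq_coeff}, replacing $r'$ and $\kappa'$ by their values at $\tau$ costs $O(m/\lambda)$. Next replace the flight by the static chord, travelled at speed $P$. This costs $O(Pm\delta)=O(m\log P)$, which is $O(m/\lambda)$ by \eqref{eq_scales}. We obtain the formula for $\bar K-K$, and also
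\[
\bar H-H=Pr'f_1+P^{-1}\kappa'\left(f_2+\ell/3\right),
\]
both up to $O(m/\lambda)$. In particular $\bar\e-\e=O(m/P^2)$. By \eqref{eq_dphi}, the increment of $\f$ is $P^{-1}\kappa'\ell/3+O(m/\lambda)$. So both formulas of the lemma hold with remainder $O(m/\lambda)$, uniformly in $z$. At $z=o$ the remainders are $O(P^{-N-1})$ and $0$ respectively. Now apply ($*$) to the remainders.
\end{proof}

\section{Excursions along the Separatrix}\label{sec_pulse}

Define
\[
R=R(P)=\left(P^{-1-\beta}\log^jP\right)^{1/2}.
\]
This will be the distance from $\Lambda$ at which one excursion ends and the next begins. By \eqref{eq_scales},
\begin{equation}\label{eq_R}
P^2R^2\asymp P|A|=O(\log P),\qquad m/\lambda=o(P^2R^2),\qquad P^{-N}=o(P^2R^2).
\end{equation}
Subscripts denote values along an orbit of $T$.

\begin{lemma}\label{lem_pulse}
Fix $C_0\ge1$. Consider a complex point of the window with $x_0=\pm e^{s}$, where $|\im s|\le\eta$, and an integer $n$, such that
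\[
\frac{P^{-N}}{C_0}\le|x_0|\le C_0R,\qquad |y_0|\le C_0|x_0|,\qquad \frac R{C_0}\le\left|e^{-s-nL}\right|\le C_0R .
\]
Define $\xi$ by $\tau_0-2s/(LP)=\tau_P+\delta\xi$. For large $P$ the first $n$ iterates are defined and lie in the window (with a larger constant). Uniformly in these data,
\begin{enumerate}[(i)]
\item $K_n-K_0=4\rho^2PA\left(\xi^jM(s)+o(1)\right)$;
\item $I_n-I_0=-4\rho^2c^{-1}PA\left(\xi^j+o(1)\right)$, and $I_i-I_0=O(\log P)$ for $i\le n$;
\item $y_n=\pm e^{-s-nL}(1+o(1))$ and $16c^2P^2x_ny_n=K_n+o(P^2R^2)$;
\item $\tau_n=\tau_0+2n/P+O(1/P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we may take the sign $+$. Note that $n=O(\log P)$ and that $\xi$ is bounded. Put $s_i=s+iL$ and $\tau_*=\tau_P+\delta\xi$. Fix a small constant $d_0$. Call an index $i$ \emph{outgoing} if $\re s_i\le\log d_0$, and \emph{incoming} if $\re s_i\ge-\log d_0$. Only boundedly many indices are neither.

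We argue by induction along the orbit. For incoming indices we assume that
\begin{equation}\label{eq_cone}
|x_i|\le C_1|y_i|,
\end{equation}
where $C_1$ is fixed in Step 3.

\emph{Step 1: the orbit follows the separatrix.} As long as it is defined, the orbit stays in the window, by \eqref{eq_slow}. By \eqref{eq_Kxy}, $K_0=O(P^2R^2)=O(\log P)$. By Lemma \ref{lem_onestep}, each step changes $K$ by $O(Pm)=O(\log P)$. Hence $K_i=O(\log^2P)$. Near $\Lambda$, \eqref{eq_Kxy} and \eqref{eq_local} now give
\begin{equation}\label{eq_linear}
x_iy_i=O(\delta^2),\qquad (x_{i+1},y_{i+1})=(e^Lx_i,e^{-L}y_i)+O(\delta d_i).
\end{equation}
For outgoing indices the inequality $|y_i|\le C_0|x_i|$ is therefore preserved, and $x_i=e^{s_i}(1+O(\delta\log P))$. During the boundedly many intermediate steps we have $z_{i+1}=T_0z_i+O(\delta)$, so $z_i$ stays within $O(\delta\log P)$ of $\zeta(s_i)$. In particular \eqref{eq_cone} holds at the first incoming index. For incoming indices, \eqref{eq_cone} and \eqref{eq_linear} give $y_i=e^{-s_i}(1+O(\delta\log P))$. Passing from the coordinates at time $\tau_i$ to those at time $\tau_P$ costs $O(\delta d_i)$. Altogether,
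\begin{equation}\label{eq_shadow}
d_i\asymp e^{-|\re s_i|},\qquad \operatorname{dist}\big(z_i,\zeta(s_i)\big)=O\left(d_i\,\delta\log P+\delta^2/d_i\right).
\end{equation}
Thus the orbit stays in the domain of $T$, and $\sum d_i^2=O(1)$. Summing \eqref{eq_slow}, we get
\begin{equation}\label{eq_times}
\tau_i=\tau_0+\frac{2i}P+O\left(\frac1P\right)=\tau_*+\frac{2s_i}{LP}+O\left(\frac1P\right).
\end{equation}

\emph{Step 2: summing the kicks.} Let $h\le n$ be incoming, and sum Lemma \ref{lem_onestep} over $0\le i<h$. The remainders add up to $O(m/\lambda+P^{-N})$. By \eqref{eq_coeff} and \eqref{eq_times}, replacing $\tau_i$ by $\tau_*$ in the coefficients costs
\[
O\Big(\frac m\lambda\sum_i(1+|s_i|)\,d_i^2\Big)=O(m/\lambda).
\]
The gradients of $f_1,f_2,g_1,g_2$ are $O(d)$. So by \eqref{eq_shadow}, replacing $z_i$ by $\zeta(s_i)$ costs
\[
O\left(Pm(\delta\log P+n\delta^2)\right)=O(m\log^2P)=O(m/\lambda).
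\]
Extending the sums to all $i\in\Z$ costs $O((|x_0|^2+|y_h|^2)\log P)$. Lemma \ref{lem_sums} holds for complex $s$ by analytic continuation. Together with \eqref{eq_R}, it gives
\begin{equation}\label{eq_summed}
\begin{aligned}
K_h-K_0&=4\rho^2P\mu(\tau_*)M(s)+o(P^2R^2)+O(|y_h|^2\log P),\\
I_h-I_0&=-4\rho^2c^{-1}P\mu(\tau_*)+o(P^2R^2)+O(|y_h|^2\log P).
\end{aligned}
\end{equation}
Here the difference between $c(\tau_P)$ and $c(\tau_*)$ in the definition of $\mu$ contributes only $O(Pm\delta)$.

\emph{Step 3: closing the induction.} We have $|y_h|\ge R/(2C_0)$. By \eqref{eq_summed}, \eqref{eq_mu} and \eqref{eq_Kxy},
\[
|x_hy_h|\le C_2R^2+o(|y_h|^2),
\]
where $C_2$ does not depend on $C_1$. Hence $|x_h|\le(4C_0^2C_2+1)|y_h|$ for large $P$. Choose $C_1>2e^{2L}(4C_0^2C_2+1)$. Then \eqref{eq_linear} gives \eqref{eq_cone} at the index $h+1$, and the induction continues up to $n$.

At $h=n$ we have $d_n=O(R)$. Now (i) and the first part of (ii) follow from \eqref{eq_summed} and \eqref{eq_mu}. The second part of (ii) follows from Lemma \ref{lem_onestep} and $\sum d_i^2=O(1)$. Part (iii) follows from Step 1 and \eqref{eq_Kxy}, and (iv) is \eqref{eq_times}.
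\end{proof}

\section{Vertically-Mapped Graphs and Pairs of Excursions}\label{sec_graphs}

By Lemma \ref{lem_pulse}(iii), the phase $\log|x_n|$ of the next excursion is, modulo $L$ and to leading order, $s+\log|K_n|$ plus a constant. After rescaling $K$, one excursion is therefore modelled by the map
\[
\bar K=K+M(s),\qquad \bar s=s+\alpha+\log|\bar K|\pmod L,
\]
where $\alpha$ depends on the speed and on the time. As in \cite{BC}, the unbounded twist produces a sequence of graphs
\[
\mathscr G_n=\left\{K=e^{-\alpha-nL}-M(s)\right\},\qquad n\in\Z,
\]
whose points keep their phase. Orbits leaving $\Lambda$ start on the circle $\{K=0\}$. The proof of the next lemma rests on the fact that this circle meets at most one of the graphs.

\begin{lemma}\label{lem_signs}
For every $\alpha\in\R$, the function $M(s+\alpha+\log M(s))-M(s)$ takes both signs on $\R$.
\end{lemma}

\begin{proof}
The function $M$ is elliptic, with periods $L$ and $i\pi$, and it has a single double pole in each cell, at $(L+i\pi)/2$. So it is an affine function of $\wp(s-(L+i\pi)/2)$, and its critical points are $0$, $L/2$ and $i\pi/2$ modulo periods. On $\R/L\Z$ it therefore has a unique maximum point $s_{\max}$ and a unique minimum point $s_{\min}$, at distance $L/2$ from each other. Put $U=\log M$. Since $|(\sech^2)'|<2\sech^2$ on $\R$, we have $|U'|<2$. Hence
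\begin{equation}\label{eq_osc}
0<U(s_{\max})-U(s_{\min})<L .
\end{equation}

The map $\Psi(s)=s+\alpha+U(s)$ of $\R/L\Z$ has degree one, so it is onto. Suppose that $M\circ\Psi\le M$ everywhere. Then $\Psi$ fixes $s_{\min}$. Any preimage of $s_{\max}$ must be $s_{\max}$, so $\Psi$ fixes $s_{\max}$ too. In other words, both $(s_{\min},0)$ and $(s_{\max},0)$ lie on vertically-mapped graphs. Then $U(s_{\max})-U(s_{\min})\in L\Z$, contradicting \eqref{eq_osc}. The inequality $M\circ\Psi\ge M$ is excluded by exchanging the roles of the two points.
\end{proof}

By Lemma \ref{lem_pulse}, two consecutive excursions at rescaled times $\xi_1$ and $\xi_2$ change $K$ in proportion to the function $\Phi$ below, and change $I$ in proportion to $\xi_1^j+\xi_2^j$.

\begin{lemma}\label{lem_pair}
Let $\alpha\in\R$, $\Delta>0$, and let a sign be prescribed. There are $\xi_1<0<\xi_2$, with $\xi_2-\xi_1=\Delta$, such that $\xi_1^j+\xi_2^j$ is nonzero and has the prescribed sign, and such that
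\[
\Phi(s)=\xi_1^jM(s)+\xi_2^jM(\Psi(s)),\qquad\text{where }\ \Psi(s)=s+\alpha+\log\left(|\xi_1|^jM(s)\right),
\]
has a simple real zero $s_*$.
\end{lemma}

\begin{proof}
Write $\xi_1=-\chi\Delta$ and $\xi_2=(1-\chi)\Delta$ with $0<\chi<1$. Since $j$ is odd, $\xi_1^j+\xi_2^j$ has the sign of $\frac12-\chi$, and $\Phi=\xi_2^j\,(M\circ\Psi)\,(1-e^F)$, where
\[
F(s,\chi)=j\log\frac\chi{1-\chi}+U(s)-U\big(s+\alpha+j\log(\chi\Delta)+U(s)\big).
\]
By Lemma \ref{lem_signs}, the analytic function $F(\cdot,\frac12)$ changes sign at some point $s_0$. Moreover
\[
\partial_\chi F(s_0,\tfrac12)\ge4j-2j\max|U'|>0 .
\]
So near $(s_0,\frac12)$ the zero set of $F$ is an analytic graph $\chi=\chi(s)$, and $\chi(s)-\frac12$ changes sign at $s_0$. Choose $s_*$ close to $s_0$, on the side that gives the prescribed sign, with $\chi'(s_*)\ne0$. For $\chi=\chi(s_*)$ we have $\partial_sF=-\chi'(s_*)\,\partial_\chi F\ne0$ at $s_*$.
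\end{proof}

\section{Accelerating Trajectories}\label{sec_acc}

\subsection{Unstable Discs}

To repeat the pair of excursions in every period we follow small holomorphic discs. In this way the uniform estimates of Lemma \ref{lem_pulse} also provide transversality.

Fix $\theta\in(0,1)$ with $\theta^3e^{L(\tau)}>1$ for all real $\tau$. Write $w=(\tau,\e)$ and $\|w\|=|\tau|+C_*|\e|$. By \eqref{eq_slow}, we can fix $C_*$ so large that $T|_\Lambda$ has Lipschitz constant at most $\theta^{-1/2}$ for small $\e$.

An \emph{unstable disc} of radius $\mathsf R$ and width $\mathsf W\ge\mathsf R$ is the graph over $\{|x|\le\mathsf R\}$ of a holomorphic map $x\mapsto(y(x),w(x))$ that is real for real $x$ and satisfies
\[
|y(x)|\le\mathsf R,\qquad \|w(x)-w(0)\|\le\mathsf W .
\]
Its \emph{centre} is the point with $x=0$. We say that $\D'$ \emph{follows} $\D$ after $n$ steps if a holomorphic branch of $T^{-n}$ maps $\D'$ into $\D$, taking real points to real points.

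\begin{lemma}\label{lem_graph}
Let $\D$ be an unstable disc for which $\mathsf W$ and $|\e(0)|$ are sufficiently small. If $\theta\mathsf R\le\mathsf R'\le\mathsf R$ and $\mathsf W'\ge\max(\theta\mathsf W,\mathsf R')$, then an unstable disc of radius $\mathsf R'$ and width $\mathsf W'$ follows $\D$ after one step.
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $\mathsf W+|\e(0)|\to0$, and $L=L(\tau(0))$. By \eqref{eq_local}, on $\D$ we have $\bar x=e^Lx+o(\mathsf R)$ and $|\bar y|\le(\theta^3+o(1))\mathsf R\le\mathsf R'$. On the circle $|x|=\theta^2\mathsf R$ we have $|e^Lx|>\mathsf R/\theta$. By Rouch\'e's theorem, $\bar x$ takes each value of modulus at most $\theta^{-1/2}\mathsf R$ exactly once inside this circle. The inverse function is holomorphic, is real on the real axis by uniqueness, and sends $0$ to a point $x_*=o(\mathsf R)$.

For $|x|\le\theta^2\mathsf R$, the Schwarz lemma gives $\|w(x)-w(x_*)\|\le(\theta^2+o(1))\mathsf W$. By ($*$), $\bar w=T|_\Lambda(w)+O(\mathsf R^2)$. Therefore
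\[
\|\bar w(x)-\bar w(x_*)\|\le\left(\theta^{3/2}+o(1)\right)\mathsf W\le\mathsf W'.\qedhere
\]
\end{proof}

\subsection{One Period of the Driving}

An unstable disc is \emph{admissible at level $P$ in period $p\in\Z$} if it has radius $R(P)$ and width $P^{-1/2}$, its centre satisfies $|\tau-p\Theta|\le\Theta/4$, and its real points satisfy $\e>0$ and $|I-P^2|\le P$.

\begin{theorem}\label{thm_step}
There are $C,P_0>0$ with the following property. Let $\D$ be admissible at a level $P\ge P_0$ in period $p$, and let $\iota\in\{+1,-1\}$. Then, for some $n$, an admissible disc $\D'$ in period $p+1$ follows $\D$ after $n$ steps, and the corresponding real orbits from $\D$ to $\D'$ satisfy
\[
C^{-1}P^{1-\beta}\log^jP\le\iota\,(I_n-I_0)\le CP^{1-\beta}\log^jP,\qquad \max_{i\le n}|I_i-I_0|\le C\log P .
\]
\end{theorem}

\begin{proof}
By periodicity we may take $p=-1$. It suffices to show that, for fixed $\iota$, every sequence of admissible discs with $P\to\infty$ has a subsequence on which the conclusion holds with a single constant $C$. Pass to a subsequence on which $A$ has constant sign and on which the representative in $[0,L)$ of
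\[
\log\frac{\rho^2|A|}{4c^2P}\pmod L
\]
converges to some $\alpha$. Since $\tau_P\to0$, the quantities $L$ and $M$ converge to those of the ellipse with ratio $\rho(0)$. Apply Lemma \ref{lem_pair} to that ellipse, with this $\alpha$, with $\Delta=2(1+\beta)/L(0)$, and with the sign of $-\iota A$. We obtain $\xi_1$, $\xi_2$, $\Phi$, $\Psi$ and $s_*$. Fix a closed complex disc $B$ centred at $s_*$, so small that $\Psi$ is holomorphic on $B$, that $s_*$ is the only zero of $\Phi$ in $B$, and that $B$ and $\Psi(B)$ lie in the strip $|\im s|\le\eta/2$.

\emph{Step 1: waiting near the major axis.} Apply Lemma \ref{lem_graph} repeatedly, with radii $\max(\theta^iR,P^{-N})$ and widths $\max(\theta^iP^{-1/2},P^{-N})$. By \eqref{eq_crude} and induction on $i$, a real orbit through these discs satisfies
\begin{equation}\label{eq_wait}
I_i-I_0=O\left(PR^2+iP^{1-2N}+iP^{-N-1}\right)=o(P^2R^2)
\end{equation}
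as long as $i=O(P)$. In particular $P\e_i=1+O(1/P)$. After $O(\log P)$ steps, during which the time of the centre changes by $o(1)$, the radius and the width are both $P^{-N}$. From then on the time of the centre increases by $(2+o(1))/P$ at each step. So after $O(P)$ steps we reach a disc $\D_1$ on which
\begin{equation}\label{eq_release}
\tau+2N\delta/L=\tau_P+\delta\xi_1+O(1/P).
\end{equation}
This disc lies in the window. On it $K=O(P^{2-2N})=o(P^2R^2)$, and $I$ varies by $O(P^{3-N})=O(1)$.

\emph{Step 2: the first excursion.} Choose an integer $n_0$ such that $x=e^{s-n_0L}$ satisfies $|x|\le P^{-N}$ and $|x|\asymp P^{-N}$ for $s\in B$. This parametrises a part of $\D_1$ by $B$. Choose $n_1$ with $e^{(n_0-n_1)L}\asymp R$, and apply Lemma \ref{lem_pulse} for $n_1$ steps. By \eqref{eq_release}, $\xi=\xi_1+o(1)$. At the end of the excursion,
\[
K=4\rho^2PA\left(\xi_1^jM(s)+o(1)\right),\qquad y=e^{-s+(n_0-n_1)L}(1+o(1)).
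\]
Part (iii) of the lemma and the definition of $\alpha$ give
\[
x=\frac{\rho^2A}{4c^2P}\,\xi_1^jM(s)\,e^{s+(n_1-n_0)L}(1+o(1))=\pm e^{\tilde s},\qquad \tilde s=\Psi(s)-\tilde n_0L+o(1),
\]
where the integer $\tilde n_0$ does not depend on $s$. Moreover $|x|\asymp|y|\asymp R$.

\emph{Step 3: the second excursion.} Let $\Gamma$ be a large constant. Choose $n_2$ such that $e^{(\tilde n_0-n_2)L}=R/\Gamma_P$ with $\Gamma\le\Gamma_P\le e^L\Gamma$, and apply Lemma \ref{lem_pulse} for $n_2$ further steps. We have
\[
n_1L=N\log P+\log(1/R)+O(1),\qquad \tilde s=-\log(1/R)+O(1).
\]
By \eqref{eq_release} and part (iv) of the lemma, the new value of $\xi$ is
\[
\xi_1+\frac{4\log(1/R)}{L\log P}+o(1)=\xi_1+\Delta+o(1)=\xi_2+o(1).
\]
At the end of the second excursion we therefore have $K=4\rho^2PA\,(\Phi(s)+o(1))$, and
\[
y=\pm\frac R{\Gamma_P}\left(e^{-\Psi(s)}+o(1)\right),\qquad
x=\pm\frac{\rho^2A}{4c^2PR^2}\,\Gamma_PR\left(e^{\Psi(s)}\Phi(s)+o(1)\right),
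\]
uniformly on $B$. Recall that $|A|\asymp PR^2$. Fix $\Gamma$ large enough. Then, for large $P$, we have $|y|\le R/2$ on $B$, and by Rouch\'e's theorem $x$ takes each value of modulus at most $3R$ exactly once in $B$. The inverse function is real on the real axis. On $B$ the variable $w$ varies by $O(\delta)$.

\emph{Step 4: the change of energy.} By \eqref{eq_wait} and Lemma \ref{lem_pulse}(ii), the total change of $I$ along a real orbit is
\[
-4\rho^2c^{-1}PA\left(\xi_1^j+\xi_2^j+o(1)\right).
\]
It has the sign $\iota$, and its modulus is of order $P|A|\asymp P^{1-\beta}\log^jP$. All intermediate changes of $I$ are $O(\log P)$.

Let $P'^2$ be the final value of $I$ at the point with $x=0$. Then $P'/P\to1$, so $R/2\le R(P')\le2R$. Let $\D'$ be the part of the final image of $B$ on which $|x|\le R(P')$. By Step 3 it is an unstable disc of radius $R(P')$ and width $P'^{-1/2}$, and the time of its centre is $o(1)$. Since $I$ varies by $O(1)$ on $\D_1$, the real points of $\D'$ satisfy $I-P'^2=O(\log P)$. Hence $\D'$ is admissible at level $P'$ in period $0$.
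\end{proof}

\subsection{Proofs of the Main Results}

Increasing $P_0$, we may assume that the levels of $\D$ and $\D'$ in Theorem \ref{thm_step} differ by at most $2$. For large $P\ge2P_0$, the disc
\[
\D^{0}=\{|x|\le R(P),\ y=0,\ \tau=0,\ \e=1/P\}
\]
is admissible. Suppose that signs $\iota_0,\iota_1,\dots$ are chosen one after another in such a way that the levels stay above $P_0$. Theorem \ref{thm_step} gives admissible discs $\D^p$, each following the previous one. The preimages of their real parts form a nested sequence of compact intervals in $\D^0$. A common point defines a billiard trajectory that visits every $\D^p$, at a time $t=p+O(1)$, with finitely many collisions between consecutive visits. Let $I^{(p)}$ be the value of $I$ at the $p$-th visit. Between this visit and the next, $E\asymp I^{(p)}$.

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $\iota_p=+1$ for all $p$. Then $I$ increases from each disc to the next along real orbits, so the levels stay above $P_0$, and
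\[
I^{(p+1)}-I^{(p)}\asymp\big(I^{(p)}\big)^{(1-\beta)/2}\log^jI^{(p)} .
\]
By the mean value theorem, the increments of $(I^{(p)})^{(1+\beta)/2}/\log^jI^{(p)}$ lie between two positive constants. Hence $I^{(p)}\asymp(p\log^jp)^{2/(1+\beta)}$. If $b/a$ has a nondegenerate critical point, then $k_1=1$, and case (a) of Lemma \ref{lem_window} gives $j=\beta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
For $i=1,2,\dots$ in turn, use the sign $+1$ until the level exceeds $2P_0+i$, and then the sign $-1$ until it falls below $2P_0$. Each stage is finite, because on a bounded range of levels the change of $I$ per period is bounded away from zero. The level never falls below $2P_0-2\ge P_0$. The resulting trajectory has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
The second harmonics in $a\dot b-b\dot a$ cancel, so this function is a trigonometric polynomial of degree at most one. If $b/a$ is not constant, the function changes sign and hence has simple zeros. Theorem \ref{thmA} then applies with $j=\gamma=1$.

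If $b/a$ is constant, let $a_0$ be the mean of $a$. Then $\kappa=-4\pi^2a^3(a-a_0)$, whose derivative with respect to $a$ is nonzero for $a>a_0$. So the maximum point of $a$ is a nondegenerate extremum of $\kappa$. With the origin placed there, we are in case (b) of Lemma \ref{lem_window} with $k_2=1$. Thus $j=1$, $\beta=3$ and $\gamma=\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} S.~Barbieri and A.~Clarke. Existence and nonexistence of invariant curves of coin billiards. arXiv:2411.13214, 2024.

\bibitem{CKT} R.~Camassa, G.~Kova\v{c}i\v{c}, and S.-K.~Tin. A Melnikov method for homoclinic orbits with many pulses. \emph{Arch. Ration. Mech. Anal.} 143, 1998.

\bibitem{Ch} B.~V.~Chirikov. A universal instability of many-dimensional oscillator systems. \emph{Phys. Rep.} 52, 1979.

\bibitem{DR} A.~Delshams and R.~Ram\'irez-Ros. Poincar\'e--Melnikov--Arnold method for analytic planar maps. \emph{Nonlinearity} 9, 1996.

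\bibitem{DFT} C.~P.~Dettmann, V.~Fain, and D.~Turaev. Splitting of separatrices, scattering maps, and energy growth for a billiard inside a time-dependent symmetric domain close to an ellipse. \emph{Nonlinearity} 31, 2018. arXiv:1706.08623.

\bibitem{fermi} E.~Fermi. On the origin of the cosmic radiation. \emph{Phys. Rev.} 75, 1949.

\bibitem{GT} V.~Gelfreich and D.~Turaev. Fermi acceleration in non-autonomous billiards. \emph{J. Phys. A} 41, 212003, 2008.

\bibitem{KMKP} J.~Koiller, R.~Markarian, S.~Oliffson Kamphorst, and S.~Pinto de Carvalho. Static and time-dependent perturbations of the classical elliptical billiard. \emph{J. Stat. Phys.} 83, 1996.

\bibitem{LL} S.~Laederich and M.~Levi. Invariant curves and time-dependent potentials. \emph{Ergodic Theory Dynam. Systems} 11, 1991.

\bibitem{LM} J.~Lamas and S.~Mar\`o. Breaking of invariant curves: from the Fermi--Ulam map to the breathing circle billiard. arXiv:2605.19493, 2026.

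\bibitem{LDS} F.~Lenz, F.~K.~Diakonos, and P.~Schmelcher. Tunable Fermi acceleration in the driven elliptical billiard. \emph{Phys. Rev. Lett.} 100, 014103, 2008.

\bibitem{LRA} A.~Loskutov, A.~B.~Ryabov, and L.~G.~Akinshin. Properties of some chaotic billiards with time-dependent boundaries. \emph{J. Phys. A} 33, 2000.

\bibitem{KP} S.~Oliffson Kamphorst and S.~Pinto de Carvalho. Bounded gain of energy on the breathing circle billiard. \emph{Nonlinearity} 12, 1999.

\bibitem{ulam} S.~M.~Ulam. On some statistical properties of dynamical systems. In \emph{Proc. Fourth Berkeley Symposium on Mathematical Statistics and Probability}, vol.~3, 1961.

\end{thebibliography}

\end{document}
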